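\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Wo}{\mathring W^{m,2}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[General elliptic operators in arbitrary domains]{General elliptic operators in arbitrary domains: rigidity of the polyharmonic operator and the Wiener test in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mayboroda and Maz'ya proved that, in an arbitrary bounded domain of $\RR^n$, $2\le n<2m$, solutions of the Dirichlet problem for $(-\Delta)^m$ have bounded derivatives of order $\lambda=[m-n/2+1/2]$, and gave capacitary conditions for continuity of these derivatives. We determine all homogeneous elliptic operators with constant real coefficients which share the boundedness property. If $n\ge3$, they are exactly the powers of second order operators. For any other operator the derivatives of order $\lambda$ can be unbounded, even at a point which is regular for $(-\Delta)^m$.

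If $n=2$, boundedness holds for every operator, and also for variable coefficients under a weak continuity assumption. In this case we prove a necessary and sufficient Wiener test, which does not depend on the operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For equations of the second order, the boundary behavior of solutions is decided by the domain alone. The maximum principle bounds the solution in any open set. Wiener's criterion \cite{W} describes, in terms of capacity, the points at which a harmonic function attains its boundary values. Finally, by the theorem of Littman, Stampacchia and Weinberger \cite{LSW}, these points stay the same when the Laplacian is replaced by any real uniformly elliptic operator in divergence form.

Consider now an operator of order $2m\ge4$ with real coefficients,
\begin{equation}\label{L}
L=(-1)^m\sum_{|\alpha|=|\beta|=m}\partial^\alpha(a_{\alpha\beta}\,\partial^\beta),
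\end{equation}
and the Dirichlet problem in a bounded domain $\Omega\subset\RR^n$,
\begin{equation}\label{D}
Lu=f\ \text{ in }\Omega,\qquad f\in C_0^\infty(\Omega),\qquad u\in\Wo(\Omega).
\end{equation}
Here $\Wo(\Omega)$ is the closure of $C_0^\infty(\Omega)$ in the norm $\|\nabla^mu\|_{L^2}$. Unless stated otherwise, the coefficients are constant and the symbol $L(\xi)=\sum a_{\alpha\beta}\xi^{\alpha+\beta}$ is positive for $\xi\ne0$.

Under geometric assumptions on $\Omega$, the polyharmonic operator is a faithful model for \eqref{L}. The Miranda--Agmon bound on $\nabla^{m-1}u$ holds for all $L$ in smooth domains \cite{Ag} and in three-dimensional Lipschitz domains \cite{PV,V}. General operators in angles and cones are treated in \cite{Ko,KMR}. In arbitrary domains, on the other hand, sharp bounds on derivatives have been obtained for $(-\Delta)^m$, in the series of papers \cite{MM1,MM2,MM3} by Mayboroda and Maz'ya; see also the survey \cite{BM}. Let us recall their results.

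Throughout the paper
\begin{equation}\label{lambda}
2\le n\le 2m-1,\qquad \lambda=[m-n/2+1/2],
\end{equation}
so that $1\le\lambda\le m-1$. The Sobolev embedding gives $u\in C^{\lambda-1}$, and $\lambda$ is the first order at which the equation matters. A point $O\in\partial\Omega$, taken as the origin, is \emph{$\lambda$-regular} for $L$ if $\nabla^\lambda u(x)\to0$ as $\Omega\ni x\to O$ for every solution of \eqref{D}. Let $\PP_l$ be the space of real homogeneous polynomials of degree $l$. Put $\Pi=\PP_\lambda$ for even $n$ and $\Pi=\PP_\lambda+|x|\PP_{\lambda-1}$ for odd $n$. With $C_{r,R}=\{r<|x|<R\}$, define
\begin{multline}\label{gamma}
\gamma_j=\inf\big\{\|\nabla^mU\|_{L^2}^2:\ U\in C_0^\infty(C_{1/4,16}),\ \ U=P\text{ near }\overline{C_{1,4}}\setminus 2^j\Omega,\\ P\in\Pi,\ \|P\|_{L^2(S^{n-1})}=1\big\}.
\end{multline}
Rescaling and division by $|x|^\lambda$ show that $\gamma_j$ is comparable to $2^{-j(2m-n)}$ times the polyharmonic capacity of $\overline{C_{2^{-j},2^{2-j}}}\setminus\Omega$ introduced in \cite{MM3}.

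\begin{theorem}[\cite{MM2,MM3}]\label{tMM}
Let $L=(-\Delta)^m$. In every bounded domain, the solution of \eqref{D} satisfies $\nabla^\lambda u\in L^\infty(\Omega)$. The point $O$ is $\lambda$-regular provided that
\begin{equation}\label{MMW}
\sum_j\gamma_j=\infty\quad(n\text{ odd}),\qquad\qquad\sum_jj\,\gamma_j=\infty\quad(n\text{ even}).
\end{equation}
\end{theorem}

A weaker condition, with the infimum over $P$ placed outside the sum, is shown in \cite{MM3} to be necessary. The proofs rest on weighted integral inequalities obtained by expansion in spherical harmonics, and they do not apply to an operator without rotational symmetry.

The known results for general $L$ in arbitrary domains concern the solution itself, in dimensions $n\ge2m$. For $n=2m$, Maz'ya \cite{M} proved a Wiener test valid for all $L$. In higher dimensions the test can fail, for strongly anisotropic operators \cite{MN} and, as Li \cite{Li} has recently shown, for $(-\Delta)^m$ as well. This leaves the question of whether Theorem~\ref{tMM} is a property of elliptic equations or of the polyharmonic equation. We answer it in all the dimensions \eqref{lambda}.

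\begin{theorem}\label{t1}
Let $2\le n\le2m-1$ and let $L$ have constant real coefficients. The following are equivalent.
\begin{enumerate}
\item[(a)] $\nabla^\lambda u\in L^\infty(\Omega)$ for every bounded domain $\Omega\subset\RR^n$ and every solution of \eqref{D}.
\item[(b)] Either $n=2$, or $L(\xi)=Q(\xi)^m$ for a positive definite quadratic form $Q$.
\end{enumerate}
\end{theorem}

If $L(\xi)=Q(\xi)^m$, then (a) is Theorem~\ref{tMM} after a linear change of variables. The rest of Theorem~\ref{t1} is contained in the next two statements.

\begin{theorem}\label{t2}
Let $3\le n\le2m-1$, and suppose that $L(\xi)$ is not a power of a quadratic form. There exist $\eps_0>0$, a domain $\Omega$ obtained from the unit ball by removing $O$ and a sequence of points tending to $O$, and a solution of \eqref{D}, such that
\begin{equation}\label{growth}
\limsup_{r\to0}\frac{\sup_{|x|<r}|u|}{r^{\lambda-\eps_0}}>0\quad(n\text{ odd}),\qquad
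\limsup_{r\to0}\frac{\sup_{|x|<r}|u|}{r^\lambda(\log\frac1r)^{\eps_0}}>0\quad(n\text{ even}).
\end{equation}
In particular, $\nabla^\lambda u\notin L^\infty(\Omega)$. Moreover, $\Omega$ satisfies \eqref{MMW}, so that $O$ is $\lambda$-regular for $(-\Delta)^m$.
\end{theorem}

In the plane we allow bounded variable coefficients, not necessarily symmetric, such that
\begin{equation}\label{coef}
\begin{gathered}
\sum a_{\alpha\beta}(x)\zeta_\alpha\zeta_\beta\ge c_0\sum\zeta_\alpha^2,\qquad |a_{\alpha\beta}(x)-a_{\alpha\beta}(y)|\le\omega(|x-y|),\\
\int_0^{1/2}\frac{\omega(r)^2}{r\log(1/r)}\,dr<\infty,
\end{gathered}
\end{equation}
with $c_0>0$ and $\omega$ nondecreasing. Any negative power of $\log(1/r)$ is an admissible modulus. Every planar elliptic operator with constant real coefficients can be written in this way, because for small $c_0$ the nonnegative binary form $L(\xi)-c_0\sum\xi^{2\alpha}$ is a sum of two squares.

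Let $j_1<j_2<\dots$ be the indices $j\ge1$ for which $\overline{C_{2^{-j},2^{2-j}}}\setminus\Omega$ is nonempty. Choose any point $y_k$ in the set with index $j_k$, and let $\theta_k\in[0,\pi/2]$ be the angle between the lines $Oy_{k-1}$ and $Oy_k$.

\begin{theorem}\label{t3}
Let $n=2$, $m\ge2$, and assume \eqref{coef}. In every bounded domain, the solution of \eqref{D} satisfies $\nabla^{m-1}u\in L^\infty(\Omega)$. The point $O\in\partial\Omega$ is $(m-1)$-regular for $L$ if and only if
\begin{equation}\label{test}
\sum_{j\ge1}j\,\gamma_j+\sum_{k\ge2}\frac{j_k}{j_k-j_{k-1}}\,\theta_k^2=\infty .
\end{equation}
In particular, all such operators of order $2m$ have the same $(m-1)$-regular points.
\end{theorem}

Let us comment on these results. By Theorem~\ref{t2}, boundedness is destroyed by arbitrarily small constant perturbations of the coefficients. For example, in $\RR^3$ the gradient is always bounded for $\Delta^2$, but not for $\Delta^2+a\partial_3^4$, however small $a>0$ is. By contrast, the example of \cite{MN} for the same operator requires $n\ge8$ and large $a$. When $n$ is odd, \eqref{growth} also excludes H\"older continuity of $\nabla^{\lambda-1}u$ with exponents close to one.

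Theorem~\ref{t3} is a counterpart of the Littman--Stampacchia--Weinberger theorem for derivatives. For $m=2$ it covers clamped plates made of inhomogeneous anisotropic materials. The second series in \eqref{test} measures how the complement turns around $O$. Suppose, for instance, that the complement near $O$ consists of $O$ and the points $2^{-10k}e^{\ii\phi_k}$, where $\phi_k-\phi_{k-1}\to0$. Then $\gamma_j=0$ for large $j$, and $O$ is regular exactly when $\sum k(\phi_k-\phi_{k-1})^2=\infty$.

We turn to the methods. Both theorems come from the fact that $(\eta\cdot x)^\lambda$ solves $Lu=0$ and vanishes on a hyperplane together with its derivatives of order less than $\lambda$. It is therefore undisturbed when points of that hyperplane are removed from the domain. If the hyperplane is slightly bent, the coefficient of $(\eta\cdot x)^\lambda$ at $O$ changes, to first order, by a Fourier multiplier applied to the displacement. The symbol of this multiplier is the sum of the zeros of a polynomial orthogonal with the weight $1/L$. Unless the symbol is linear, a suitable bend increases the coefficient, and the gain can be repeated on smaller scales (Section~\ref{sC}). In Section~\ref{sA} we show that linearity for all hyperplanes forces $L=Q^m$ when $n\ge3$. In the plane linearity is automatic, and the corresponding cancellation yields an energy estimate with a logarithmic weight (Section~\ref{sP}).

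Logarithmic weights were used for $n=2m$ in \cite{M} and for $(-\Delta)^m$ in \cite{MM2,MM3}. The general plan of replacing a hypersurface by many small obstacles and iterating an amplifying configuration appears in \cite{Li}, where the amplification has a different source, namely a capacitary potential exceeding $2$. Other classical tools are credited where they are used.

\section{Notation and Hardy-type inequalities}

We write $B_r(x)$ for a ball, $B_r=B_r(O)$, and
\[
\B(u,v)=\int\sum a_{\alpha\beta}\,\partial^\beta u\,\partial^\alpha v\,dx,\qquad |w|_*=\|\nabla^mw\|_{L^2(\RR^n)},
\]
\[
\|w\|_{(r)}=\sum_{l=0}^mr^{l-\lambda-n/2}\|\nabla^lw\|_{L^2(B_r)} .
\]
For $P\in\PP_\lambda$ the norm $\|P\|_{(r)}$ does not depend on $r$. The equation $Lu=0$ in an open set $D$ means that $\B(u,\varphi)=0$ for all $\varphi\in\Wo(D)$. Elements of $\Wo(D)$ are extended by zero. The constants $C,c>0$ depend only on $L$.

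A function $w\in W^{m,2}_{loc}\subset C^{\lambda-1}$ is called \emph{flat} on a set if $\nabla^lw=0$ there for $0\le l<\lambda$. Every $w\in\Wo(\Omega)$ is flat on $\RR^n\setminus\Omega$. We fix $\chi\in C_0^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{B_1}$.

\begin{lemma}\label{lH}
Put $\mathfrak l(r)=1$ for odd $n$ and $\mathfrak l(r)=\log(e/r)$ for even $n$. If $w\in\Wo(B_1)$ is flat at $O$, then for $0<r\le1$
\begin{equation}\label{H1}
\sum_{l=0}^{m}\big\||x|^{l-m}\,\mathfrak l(|x|)^{-1}\nabla^lw\big\|_{L^2(B_1)}\le C|w|_*,
\end{equation}
\begin{equation}\label{H2}
\|w\|_{(r)}\le Cr^{-1/2}|w|_*\quad(n\text{ odd}),\qquad \|w\|_{(r)}\le C\,\mathfrak l(r)^{1/2}|w|_*\quad(n\text{ even}).
\end{equation}
If a compact set $K\subset B_1$ has at most one accumulation point, then $\Wo(B_1\setminus K)$ consists of all $w\in\Wo(B_1)$ which are flat on $K$.
\end{lemma}

\begin{proof}
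Apply the one-dimensional Hardy inequality to $\nabla^lw$ along rays, for $l=m-1,\dots,0$. If $2(l-m)+n>0$ we use the vanishing at $|x|=1$, and no logarithm is needed. If $2(l-m)+n<0$, that is, $l<\lambda$, we use the vanishing at $O$. The remaining case, $n$ even and $l=\lambda$, is the logarithmic Hardy inequality. This gives \eqref{H1}, and also \eqref{H2} except for the terms with $n$ even and $l\le\lambda$. For these, the Cauchy--Schwarz inequality along rays gives
\[
\|\nabla^\lambda w(r\,\cdot)\|_{L^2(S^{n-1})}\le C\,\mathfrak l(r)^{1/2}\big\||x|^{1-n/2}\nabla^{\lambda+1}w\big\|_{L^2}\le C\,\mathfrak l(r)^{1/2}|w|_*,
\]
and the lower derivatives are obtained by integration from $O$.

There are cut-off functions $0\le\phi_i\le1$, vanishing near $O$ and equal to $1$ outside shrinking balls, with $|\nabla^l\phi_i|\le C|x|^{-l}/\mathfrak l(|x|)$ for $1\le l\le m$. For even $n$ one takes functions of $\log\mathfrak l(|x|)$. By \eqref{H1}, $|\phi_iw-w|_*\to0$. The last assertion follows by applying this first at the accumulation point of $K$ and then at the finitely many points which remain.
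\end{proof}

\section{Regularity of solutions in planar domains}\label{sP}

In Sections \ref{sP}--\ref{sN} we assume that $n=2$, $\lambda=m-1$, $O\notin\Omega$, and that \eqref{coef} holds. Let $L_0$ and $\B_0$ be the operator and the form with coefficients frozen at $O$. The frozen symbols lie in a compact family of elliptic symbols, so the constants below do not depend on the choice of the origin. Put $\PP=\PP_\lambda$ and
\[
A_j=C_{2^{-j},2^{2-j}},\quad \chi_j(x)=\chi(2^jx),\quad\zeta_j=\chi_{j-1}-\chi_j,\quad \|w\|_j=\sum_{l=0}^m2^{j(m-l)}\|\nabla^lw\|_{L^2(A_j)}.
\]
Thus $\zeta_j\in C_0^\infty(A_j)$, and $\nabla\chi_j$ is supported in $A_j\cap A_{j+1}$. With $\omega_j=\omega(2^{2-j})$, condition \eqref{coef} and dominated convergence give
\begin{equation}\label{epss}
\eps_s^2:=\sum_{j>s}\frac{\omega_j^2}{j-s}\longrightarrow0\qquad\text{as }s\to\infty .
\end{equation}

\subsection{Logarithmic solutions and Poincar\'e-type inequalities}

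\begin{lemma}\label{lG}
There is a linear map $\Phi:\PP\to C^\infty(\RR^2\setminus\{O\})$, with $\Phi[P](tx)=t^\lambda\Phi[P](x)$ for all real $t\ne0$, such that $\Gamma[P]=-P\log_2|x|+\Phi[P]$ satisfies $L_0\Gamma[P]=0$ away from $O$, and
\[
\langle P',P\rangle:=\int P'\,L_0\big((1-\chi)\Gamma[P]\big)\,dx
\]
is a scalar product on $\PP$.
\end{lemma}

\begin{proof}
We use plane waves, as in \cite{J}. For $q\in\PP$ let
\[
P_q(x)=\int_{S^1}(x\cdot\xi)^\lambda\frac{q(\xi)}{L_0(\xi)}\,d\xi,\qquad
\Gamma_q(x)=-\int_{S^1}(x\cdot\xi)^\lambda\log_2|x\cdot\xi|\,\frac{q(\xi)}{L_0(\xi)}\,d\xi .
\]
The form $q(\partial)P_{q'}=\lambda!\int_{S^1}qq'/L_0$ is symmetric and positive definite, so $q\mapsto P_q$ is bijective. Set $\Gamma[P_q]=\Gamma_q$; this function has the stated structure. Since $2m=2\lambda+2$,
\[
L_0\Gamma_q=(-1)^\lambda\lambda!\,q(\partial)\Delta\int_{S^1}\log_2|x\cdot\xi|\,d\xi=c\,(-1)^\lambda q(\partial)\delta,\qquad c>0 .
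\]
The distribution $L_0(\chi\Gamma_q)$ annihilates $\PP$. Hence $\langle P_{q'},P_q\rangle=c\,q(\partial)P_{q'}$.
\end{proof}

Let $|\cdot|$ be the corresponding norm on $\PP$, and let $\Gamma_j[P](x)=2^{-j\lambda}\Gamma[P](2^jx)$, so that $\Gamma_j[P]=\Gamma[P]-jP$. For $u\in\Wo(\Omega)$ define $p_j=p_j(u)\in\PP$ by
\[
\langle p_j,P\rangle=\int u\,L_0\big((1-\chi_j)\Gamma_j[P]\big)\,dx,\qquad P\in\PP .
\]
The map $u\mapsto p_j$ reproduces the elements of $\PP$, and $|p_j|\le C\min(\|u\|_j,\|u\|_{j+1})$. We set
\[
e_j=\|\nabla^mu\|_{L^2(A_j)},\qquad d_j=\|u-p_j\|_j,\qquad E_s=\|\nabla^mu\|_{L^2(B_{2^{1-s}})} .
\]

\begin{lemma}\label{lP}
For $u\in\Wo(\Omega)$ and $P\in\PP$,
\begin{equation}\label{Poin}
e_j^2\le d_j^2\le C\sum_{i\ge j}2^{j-i}e_i^2,\qquad |p_j-p_{j-1}|\le Ce_j,
\end{equation}
\begin{equation}\label{rec}
\langle p_j-p_{j-1},P\rangle=\B(u,\chi_{j-1}P)+\B(u,\zeta_j\Gamma_j[P])+O(\omega_je_j|P|).
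\end{equation}
\end{lemma}

\begin{proof}
To bound $d_j$ we may take $j=0$. Fix $1<q<4/3$. By H\"older's inequality,
\[
X:=\|\nabla^mu\|_{L^q(B_4)}\le C\big\||x|^{1/2}\nabla^mu\big\|_{L^2(B_4)} .
\]
There is a polynomial $\pi$ of degree at most $\lambda$ with $\|u-\pi\|_{W^{m,q}(B_4)}\le CX$. The space $W^{m,q}(B_4)$ embeds into $C^{\lambda-1}$ and into $W^{m-1,2}$. Since $u$ is flat at $O$, the coefficients of $\pi$ of degree less than $\lambda$ are $O(X)$. So the leading part $\pi_0\in\PP$ satisfies $\|u-\pi_0\|_0\le CX+e_0$. As $|p_0-\pi_0|\le C\|u-\pi_0\|_0$, the bound on $d_0$ follows.

Next, $(1-\chi_j)\Gamma_j[P]-(1-\chi_{j-1})\Gamma_{j-1}[P]=Z-P$, where $Z=\chi_{j-1}P+\zeta_j\Gamma_j[P]\in C_0^\infty$. Therefore $\langle p_j-p_{j-1},P\rangle=\B_0(u,Z)$. The function $\nabla^mZ$ is supported in $A_j$ and has $L^2$ norm at most $C|P|$. This gives the remaining assertions.
\end{proof}

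For $y\ne0$ let $P_y\in\PP$ be a multiple of $(x_1y_2-x_2y_1)^\lambda$ with $|P_y|=1$. The map $\RR y\mapsto\RR P_y$ is an embedding of the projective line. Hence $\min_\pm|P_y\pm P_{y'}|$ is comparable to the angle between the lines $\RR y$ and $\RR y'$. Part (ii) of the next lemma provides the cancellation which is special to the plane.

\begin{lemma}\label{lS}
{\rm(i)} If $w$ is flat at $y\in\overline{A_j}$ and $b\in\PP$, then $\dist(b,\RR P_y)\le C\|w-b\|_j$.

{\rm(ii)} There is a Lipschitz map $\mathcal S:\PP\to\PP$, $\mathcal S(0)=0$, such that for every $y\neq0$ and $P\in\RR P_y$
\[
\Gamma[P]-\mathcal S(P)=g_P\,P,\qquad g_P\in C^\infty(\overline{A_0}),\qquad\|g_P\|_{C^m(A_0)}\le C .
\]
\end{lemma}

\begin{proof}
(i) Take $j=0$. By the Sobolev embedding, $|\nabla^{\lambda-1}b(y)|\le C\|w-b\|_0$. The kernel of $b\mapsto\nabla^{\lambda-1}b(y)$ is $\{b:\ y\cdot\nabla b=0\}=\RR P_y$. By rotation, the resulting constant is uniform in $y$.

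(ii) For $P\in\RR P_y$ put $\mathcal S(P)(x)=\sum_{|\alpha|=\lambda}\partial^\alpha\Phi[P](y)\,x^\alpha/\alpha!$. This is well defined, because $\nabla^\lambda\Phi[P]$ is constant on $\RR y\setminus\{O\}$. The derivatives of order $\lambda$ of $\Phi[P]-\mathcal S(P)$ vanish on this punctured line. By Euler's relation, so do all the lower derivatives. Hence for $P\ne0$ the quotient $(\Phi[P]-\mathcal S(P))/P$ is smooth on $\overline{A_0}$, with uniform bounds, and we obtain $g_P$ by subtracting $\log_2|x|$.

The cone $\bigcup_y\RR P_y$ meets the unit sphere of $\PP$ in a compact smooth curve, on which $\mathcal S$ is smooth. Being homogeneous of degree one, $\mathcal S$ is Lipschitz on the cone. Take any Lipschitz extension to $\PP$.
\end{proof}

\subsection{Main estimates}

\begin{proposition}\label{pB}
Let $u,v\in\Wo(\Omega)$, with $Lu=0$ in $\Omega\cap B_{2^{1-s}}$. Let $b_j\in\PP$ for $s<j\le T$, and put
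\[
\delta_j=\|v-b_j\|_j,\qquad b_*=\max_j|b_j|,\qquad I_j=\int\chi_{j-1}\sum a_{\alpha\beta}\,\partial^\beta u\,\partial^\alpha v\,dx .
\]
Then, with all sums taken over $s<j\le T$,
\begin{equation}\label{bil}
\Big|\sum\big(\langle p_j-p_{j-1},b_j\rangle+I_j\big)\Big|\le CE_s\Big(b_*+\big(\sum\delta_j^2\big)^{1/2}\Big)+Cb_*\,\eps_s\Big(\sum(j-s)e_j^2\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We sum \eqref{rec} with $P=b_j$. By the Cauchy--Schwarz inequality, the errors give the last term of \eqref{bil}. Since $\chi_{j-1}v$ is an admissible test function,
\[
\B(u,\chi_{j-1}b_j)=\B\big(u,\chi_{j-1}(b_j-v)\big)=-I_j+O(e_j\delta_j).
\]

We claim that
\begin{equation}\label{cancel}
\big|\B\big(u,\zeta_j(\Gamma_j[b_j]-\mathcal S(b_j))\big)\big|\le Ce_j\delta_j .
\end{equation}
If $A_j\subset\Omega$, the left-hand side is zero. Otherwise $v$ is flat at some $y\in A_j$, and Lemma~\ref{lS} gives $P\in\RR P_y$ with $|P-b_j|\le C\delta_j$. With $g=g_P(2^j\cdot)$,
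\[
\Gamma_j[b_j]-\mathcal S(b_j)-gv=\Gamma_j[b_j-P]-\big(\mathcal S(b_j)-\mathcal S(P)\big)+g\,(P-v).
\]
The right-hand side is $O(\delta_j)$ in the norm $\|\cdot\|_j$, while $\B(u,\zeta_jgv)=0$. This proves \eqref{cancel}.

It remains to sum the terms $\B(u,\zeta_j\mathcal S_j)$, where $\mathcal S_j=\mathcal S(b_j)$. We have
\[
\sum_{j=s+1}^T\zeta_j\mathcal S_j=\chi_s\mathcal S_{s+1}-\chi_T\mathcal S_T+\sum_{j=s+1}^{T-1}\chi_j(\mathcal S_{j+1}-\mathcal S_j).
\]
Here $|\mathcal S_{j+1}-\mathcal S_j|\le C|b_{j+1}-b_j|\le C(\delta_j+\delta_{j+1})$, because $A_j$ and $A_{j+1}$ overlap. Also $|\B(u,\chi_jP)|\le C\min(e_j,e_{j+1})|P|$ for $P\in\PP$, and $\sum_{j>s}e_j^2\le2E_s^2$. The estimate \eqref{bil} follows.
\end{proof}

\begin{proposition}\label{pE}
There is $s_0$, depending only on $L$, with the following property. If $s\ge s_0$, $u\in\Wo(\Omega)$ and $Lu=0$ in $\Omega\cap B_{2^{1-s}}$, then
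\begin{equation}\label{energy}
\sup_{j>s}|p_j|^2+\sum_{j>s}(j-s)d_j^2\le C\big(|p_s|^2+E_s^2\big).
\end{equation}
\end{proposition}

\begin{proof}
Take $v=u$ and $b_j=p_j$ in \eqref{bil}. Put $M_T=\max_{s<j\le T}|p_j|$ and $Y_T=\sum_{s<j\le T}(j-s)e_j^2$. We have
\[
\sum_{s<j\le T}\langle p_j-p_{j-1},p_j\rangle\ge\tfrac12\big(|p_T|^2-|p_s|^2\big).
\]
For $s<i\le T$, the sum $\sum_{s<j\le T}\chi_{j-1}$ is at least $i-s-1$ on $A_i$. So $Y_T\le C\sum I_j+2E_s^2$ by \eqref{coef}. By \eqref{Poin}, $\sum_{j>s}d_j^2\le CE_s^2$. Young's inequality now gives
\[
|p_T|^2+Y_T\le C\big(|p_s|^2+E_s^2\big)+\big(\tfrac14+C\eps_s^2\big)M_T^2 .
\]
By \eqref{epss}, the last coefficient is at most $1/2$ for $s\ge s_0$. The right-hand side is nondecreasing in $T$, so $M_T^2+Y_T\le C(|p_s|^2+E_s^2)$. Let $T\to\infty$ and use \eqref{Poin} again.
\end{proof}

\begin{corollary}\label{cB}
Every solution of \eqref{D} satisfies $\nabla^\lambda u\in L^\infty(\Omega)$. If $O\in\partial\Omega$, the following are equivalent: $\nabla^\lambda u(x)\to0$ as $x\to O$; $\ p_j\to0$; $\ \liminf|p_j|=0$.
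\end{corollary}

\begin{proof}
Polynomials of degree $m-1$ solve $Lu=0$. Hence Widman's hole-filling argument \cite{Wi} and Morrey's Dirichlet growth theorem show that $\nabla^{m-1}u$ is locally H\"older continuous in $\Omega$. They also give
\begin{equation}\label{int}
|\nabla^\lambda u(x)|\le C\|u(x+\cdot)\|_{(t)}\qquad\text{if }Lu=0\text{ in }B_t(x)\subset\Omega .
\end{equation}
Suppose that $Lu=0$ in $\Omega\cap B_r(x_0)$ and that $r$ is small. We claim that
\begin{equation}\label{sup}
\sup_{\Omega\cap B_{r/2}(x_0)}|\nabla^\lambda u|\le C\|u(x_0+\cdot)\|_{(r)} .
\end{equation}
Let $x\in\Omega\cap B_{r/2}(x_0)$ and $d=\dist(x,\partial\Omega)$. If $d\ge r/100$, use \eqref{int}. Otherwise move the origin to a boundary point nearest to $x$, and choose $s$ with $r/8<2^{1-s}\le r/4$. Then $B_{d/4}(x)\subset A_j$ for some $j>s$. By \eqref{int} and \eqref{energy},
\[
|\nabla^\lambda u(x)|\le C(|p_j|+d_j)\le C(|p_s|+E_s),
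\]
which proves \eqref{sup}. Since $f$ vanishes near $\partial\Omega$, boundedness follows.

Return to the original origin. Summing \eqref{energy} over the annuli gives $\|u\|_{(2^{1-s})}\le C(|p_s|+E_s)$, and $E_s\to0$. By \eqref{sup}, $\liminf|p_j|=0$ implies $\nabla^\lambda u\to0$. Conversely, $\nabla^\lambda u=0$ almost everywhere outside $\Omega$, and $2^j\|\nabla^\lambda(u-p_j)\|_{L^2(A_j)}\le d_j\to0$. So $\nabla^\lambda u\to0$ implies $p_j\to0$.
\end{proof}

\section{Sufficient condition for $(m-1)$-regularity}

Put $\ell_k=j_k-j_{k-1}$, and note that
\begin{equation}\label{jl}
1\le\frac{j_k}{\ell_k}=1+\frac{j_{k-1}}{\ell_k}\le1+j_{k-1}\le j_k .
\end{equation}
We first show that $p_j$ is almost an affine function of $j$ on those scales where the complement is absent.

\begin{lemma}\label{lgap}
Under the assumptions of Proposition~\ref{pE}, let $\varrho_k$ be the largest distance from the points $p_j$, $j_{k-1}\le j\le j_k$, to the segment $[p_{j_{k-1}},p_{j_k}]$. Then
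\[
\sum_{k:\ j_{k-1}\ge s}\big(\varrho_k^2+|p_{j_k}-p_{j_{k-1}}|^2\big)\le C\big(|p_s|^2+E_s^2\big).
\]
\end{lemma}

\begin{proof}
Let $G_k=\{j:\ j_{k-1}<j<j_k\}$. For $j\in G_k$ we have $A_j\subset\Omega$. Hence $\B(u,\zeta_j\Gamma_j[P])=0$ and $\B(u,\chi_{j-1}P)=\B(u,\chi_jP)$. By \eqref{rec} there is $F_k\in\PP$ such that
\[
p_j-p_{j-1}=F_k+O(\omega_je_j),\qquad|F_k|\le Ce_j,\qquad j\in G_k .
\]
Put $r_k=e_{j_k}+\sum_{G_k}\omega_je_j$. Then $\varrho_k\le Cr_k$ and $|p_{j_k}-p_{j_{k-1}}|\le(\ell_k-1)|F_k|+Cr_k$. Since $\sum_{G_k}(j-s)\ge(\ell_k-1)^2/2$,
\[
(\ell_k-1)^2|F_k|^2\le C\sum_{G_k}(j-s)e_j^2 .
\]
Also $\sum_kr_k^2\le2(1+\eps_s^2)\sum_{j>s}(j-s)e_j^2$. It remains to apply \eqref{energy}.
\end{proof}

\begin{proposition}\label{psuf}
If $O$ is not $(m-1)$-regular, then both series in \eqref{test} converge.
\end{proposition}

\begin{proof}
By Corollary~\ref{cB}, some solution of \eqref{D} has $\liminf|p_j|>0$. We normalize it so that $|p_j|\ge1$ for large $j$. By \eqref{energy}, $\sum jd_j^2<\infty$.

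Fix $\phi\in C_0^\infty(C_{1/4,16})$ equal to $1$ near $\overline{A_0}$. In the rescaled definition \eqref{gamma} use the functions $\phi(2^j\cdot)(p_j-u_i)$, suitably normalized, where $u_i\in C_0^\infty(\Omega)$ tend to $u$. In view of \eqref{Poin} we get $\gamma_j\le C\sum_{|i-j|\le2}d_i^2$ for large $j$. So $\sum j\gamma_j<\infty$.

By Lemma~\ref{lS}(i), for large $k$,
\[
\theta_k\le C\big(|p_{j_k}-p_{j_{k-1}}|+d_{j_k}+d_{j_{k-1}}\big).
\]
The last two terms contribute a convergent series to \eqref{test}, by \eqref{jl}. For the first term, \eqref{Poin} gives
\[
\frac{j_k}{\ell_k}|p_{j_k}-p_{j_{k-1}}|^2\le|p_{j_k}-p_{j_{k-1}}|^2+Cj_{k-1}\sum_{j_{k-1}<j\le j_k}e_j^2 .
\]
This is summable in $k$, by Lemma~\ref{lgap} and \eqref{energy}.
\end{proof}

\section{Necessary condition for $(m-1)$-regularity}\label{sN}

The following statement, together with Corollary~\ref{cB} and Proposition~\ref{psuf}, completes the proof of Theorem~\ref{t3}.

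\begin{proposition}
If both series in \eqref{test} converge, then $O$ is not $(m-1)$-regular.
\end{proposition}

\begin{proof}
\emph{Step 1: a reduction.} It suffices to find $s\ge s_0$ and $u\in\Wo(\Omega)$ such that
\begin{equation}\label{goal}
Lu=0\ \text{ in }\Omega\cap B_{2^{1-s}},\qquad\limsup|p_j(u)|\ge1/2 .
\end{equation}
Indeed, then $Lu=(1-\chi_s)Lu$ in the dual space $W^{-m,2}(\Omega)$. Approximate $Lu$ in this space by $g\in C_0^\infty(\Omega)$, and let $\tilde u$ solve \eqref{D} with $f=(1-\chi_s)g$. The norm $|\tilde u-u|_*$ is as small as we please, and $L(\tilde u-u)=0$ in $\Omega\cap B_{2^{-s}}$. By \eqref{energy}, with $s+1$ in place of $s$, we can achieve $\limsup|p_j(\tilde u)|\ge1/4$. So $O$ is irregular by Corollary~\ref{cB}.

If there are finitely many $j_k$, then $O$ is isolated in $\partial\Omega$. In that case $u=\chi_{s-1}P$, with $|P|=1$ and $s$ large, satisfies \eqref{goal} by Lemma~\ref{lH}. We assume from now on that the sequence $j_k$ is infinite.

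\emph{Step 2: a comparison function.} For $j=j_k$ choose $b_j\in\PP$ and $U_j\in C_0^\infty(C_{2^{-j-2},2^{4-j}})$ with
\[
|b_j|=1,\qquad U_j=b_j\ \text{ near }\overline{A_j}\setminus\Omega,\qquad|U_j|_*^2\le C\gamma_j+2^{-j}.
\]
By Lemma~\ref{lS}(i), $\dist(b_{j_k},\RR P_{y_k})\le C|U_{j_k}|_*$. Changing the signs of the pairs $(b_{j_k},U_{j_k})$ successively, we may assume that
\[
\vartheta_k:=|b_{j_k}-b_{j_{k-1}}|\le C\big(\theta_k+|U_{j_k}|_*+|U_{j_{k-1}}|_*\big).
\]
Then $\sum(j_k/\ell_k)\vartheta_k^2<\infty$, by the hypothesis and \eqref{jl}. For $j_{k-1}<j<j_k$ let $U_j=0$, and define $b_j$ by affine interpolation in $j$. Put
\[
v=\sum_{j\ge j_1}\zeta_j(b_j-U_j),\qquad\delta_j=\|v-b_j\|_j .
\]
For $j>j_1$ we have $\delta_j\le C\sum_{|i-j|\le1}(|b_i-b_j|+|U_i|_*)$, and therefore $\sum j\delta_j^2<\infty$. The partial sums of the series for $v$ belong to $C_0^\infty(\Omega)$ and are bounded in $|\cdot|_*$. Hence $v\in\Wo(\Omega)$.

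\emph{Step 3: the solution.} Choose $s\ge s_0$ among the $j_k$ so large that
\[
\epsilon^2:=\eps_s^2+\sum_{j\ge s}j\delta_j^2+\sum_{k:\ j_k>s}\vartheta_k^2
\]
is small. By the Lax--Milgram lemma there is $w\in\Wo(\Omega\cap B_{2^{1-s}})$, $|w|_*\le C\epsilon$, such that $u=v+w$ solves the equation in \eqref{goal}. Then $E_s+|p_s-b_s|\le C\epsilon$. So the left-hand sides in \eqref{energy} and in Lemma~\ref{lgap} are at most $C$. In Proposition~\ref{pB} we have $\sum|I_j|\le C\sum_{j>s}(j-s)e_j\delta_j\le C\epsilon$. Consequently,
\begin{equation}\label{N1}
\Big|\sum_{s<j\le T}\langle p_j-p_{j-1},b_j\rangle\Big|\le C\epsilon\qquad\text{for all }T>s .
\end{equation}

Let $j_{k-1}\ge s$ and $i\in\{j_{k-1},j_k\}$. By Lemma~\ref{lS}(i), applied to $u$ and to $v$, $\dist(p_i,\RR b_i)\le C(d_i+\delta_i)$. Since $b_{j_{k-1}}$ and $b_{j_k}$ are unit vectors, $|\langle b_i,b_{j_k}-b_{j_{k-1}}\rangle|=\vartheta_k^2/2$. Thus
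\[
|\langle p_i,b_{j_k}-b_{j_{k-1}}\rangle|\le C\vartheta_k(\vartheta_k+d_i+\delta_i).
\]
For $j_{k-1}<j\le j_k$ we have $b_j-b_{j-1}=(b_{j_k}-b_{j_{k-1}})/\ell_k$, and $p_{j-1}$ lies within $\varrho_k$ of the segment $[p_{j_{k-1}},p_{j_k}]$. Note also that $d_s\le C\epsilon$. Hence
\begin{equation}\label{N2}
\sum_{j>s}|\langle p_{j-1},b_j-b_{j-1}\rangle|\le C\sum_{k:\ j_k>s}\vartheta_k\big(\vartheta_k+\varrho_k+d_{j_k}+d_{j_{k-1}}+\delta_{j_k}+\delta_{j_{k-1}}\big)\le C\epsilon .
\end{equation}
The general terms of \eqref{N1} and \eqref{N2} add up to $\langle p_j,b_j\rangle-\langle p_{j-1},b_{j-1}\rangle$. Therefore
\[
|p_T|\ge\langle p_T,b_T\rangle\ge\langle p_s,b_s\rangle-C\epsilon\ge1-C\epsilon,
\]
which gives \eqref{goal} for small $\epsilon$.
\end{proof}

\section{An algebraic characterization of the polyharmonic operator}\label{sA}

From now on $3\le n\le2m-1$ and the coefficients are constant. For nonzero orthogonal vectors $\xi,\eta\in\RR^n$, let $\pi_l(t)=\pi_l(t;\xi,\eta)$, $0\le l\le\lambda$, be the monic orthogonal polynomials for the measure $dt/L(\xi+t\eta)$ on $\RR$. They exist because $\lambda\le m-1$. Define $\sigma$ by
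\[
\pi_\lambda(t)=t^\lambda-\sigma(\xi,\eta)\,t^{\lambda-1}+\cdots .
\]
The function $\sigma$ is real and smooth, and $\sigma(c\xi,\eta)=c\,\sigma(\xi,\eta)$ for all real $c\ne0$.

\begin{proposition}\label{pA}
If $\sigma(\cdot,\eta)$ is linear on $\eta^\perp$ for every $\eta\neq 0$, then $L=Q^m$ for a positive definite quadratic form $Q$.
\end{proposition}

\begin{proof}
The hypothesis passes to subspaces, and $L^{1/m}$ is a quadratic form as soon as it is one on every three-dimensional subspace. So let $n=3$. Put $k=m-\lambda\ge1$.

\emph{Step 1: a Wronskian.} Let $E$ be a line in $\mathbb{CP}^2$ with an affine parameter $t$. Suppose that $L|_E=L_+L_-$, where $L_\pm(t)$ are coprime polynomials of degree $m$. The space
\[
X=\{r_1L_++r_2L_-:\ \deg r_1,\deg r_2<k\}
\]
has dimension $2k$ and consists of polynomials of degree at most $m+k-1=\lambda+2k-1$. For $l<\lambda$ the function $r_2t^l/L_+$ is $O(t^{-2})$ at infinity. Therefore
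\begin{equation}\label{res}
\sum_{z:\ L_+(z)=0}\operatorname*{Res}_{t=z}\frac{g(t)\,t^l}{L|_E(t)}=0,\qquad g\in X,\quad0\le l<\lambda .
\end{equation}
Let $D_E\not\equiv0$ be the Wronskian of a basis of $X$. The Wronskian is a covariant of binary forms. So, up to a constant factor, $D_E$ is a binary form of degree $2k\lambda$ on $E$ which depends only on the unordered splitting of the zeros of $L|_E$.

For a real line $\xi+t\eta$, with $\xi\perp\eta$, we always split the zeros according to the sign of $\operatorname{Im}t$. This splitting does not depend on the real parametrization. Now \eqref{res} says that $X$ is orthogonal, with the weight $1/L$, to the polynomials of degree less than $\lambda$. Hence $X$ has a basis of the form
\[
t^d+(\text{terms of degree}<\lambda),\qquad\lambda\le d\le\lambda+2k-1,
\]
whose first element is $\pi_\lambda$. The Wronskian of monomials $t^{d_1},\dots,t^{d_{2k}}$ is $\prod_{i<j}(d_j-d_i)\,t^{\sum d_i-k(2k-1)}$. Replacing the exponent $\lambda$ by $\lambda-1$ multiplies the product by $2k$, and any other replacement lowers the degree by at least two. Thus
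\begin{equation}\label{Wr}
D_E(\xi+t\eta)=c\,\big(t^{2k\lambda}-2k\,\sigma(\xi,\eta)\,t^{2k\lambda-1}+\cdots\big),\qquad c\ne0 .
\end{equation}
We regard a real line also as a plane in $\RR^3$. Since $X$ is closed under conjugation, $D_E$ may be taken real. By \eqref{Wr} it has no zeros on $E\setminus\{0\}$, so we take it positive. Then \eqref{Wr} reads $\partial_\xi\log D_E(\eta)=-2k\sigma(\xi,\eta)$.

\emph{Step 2: the forms $D_E$ come from one polynomial.} By hypothesis,
\[
\Theta_\eta(\xi+c\eta)=-2k\,\sigma(\xi,\eta)+2k\lambda c,\qquad\xi\perp\eta,
\]
defines a smooth $1$-form on $\RR^3\setminus\{0\}$. Its restriction to each plane $E$ through the origin is $d\log D_E$. So the restriction $\Theta_0$ of $\Theta$ to $S^2$ is invariant under the antipodal map and has zero integral over every great circle. Hence $d\Theta_0=g\,dS$, where $g$ is odd and has zero integral over every hemisphere.

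By Funk's theorem \cite{F}, $g=0$. Indeed, by the Funk--Hecke formula, integration over hemispheres multiplies a spherical harmonic of degree $l$ by $2\pi$ times the integral of the $l$-th Legendre polynomial over $[0,1]$, and this is nonzero for odd $l$.

So $\Theta=d\log M$, where $M>0$ is homogeneous of degree $2k\lambda$, and
\begin{equation}\label{prop}
M|_E\ \text{ is a constant multiple of }D_E
\end{equation}
for all real $E$. In particular, $M$ is a polynomial of degree at most $2k\lambda$ on each affine line. By Lagrange interpolation, $M$ is a polynomial.

\emph{Step 3: continuation to complex lines.} Write $L=\prod f_\nu^{a_\nu}$ with distinct irreducible complex forms $f_\nu$ of degrees $n_\nu$. Let $\mathcal C_\nu\subset\mathbb{CP}^2$ be their zero sets and $\mathcal C=\bigcup\mathcal C_\nu$. The polynomial $f_\nu(\xi+t\eta)$ has no real zeros, and $\xi$ can be moved to $-\xi$ within $\eta^\perp\setminus\{0\}$. So exactly half of its zeros lie in the upper half-plane. In particular, $n_\nu\ge2$.

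Let $\mathcal U$ be the set of complex lines which meet $\mathcal C$ in $\sum n_\nu$ distinct points. It is nonempty and Zariski open, so it contains a real line. The splitting of the zeros on this line can be continued along any path in $\mathcal U$. The relation \eqref{prop} is a system of holomorphic equations for $E$. It holds for nearby real lines, hence for nearby complex lines, and so it persists under the continuation.

Fix $\nu$. The pairs of distinct points of $\mathcal C_\nu$ whose joining line lies in $\mathcal U$ form a Zariski open subset of the irreducible variety $\mathcal C_\nu\times\mathcal C_\nu$. This set is therefore path connected; this is the usual monodromy argument, see \cite[Chapter III]{ACGH}. Starting from an upper and a lower zero on the real line, we conclude the following. For every such pair, \eqref{prop} holds on the joining line for some splitting which separates the two points.

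\emph{Step 4: tangent lines.} Put $a=a_\nu$ and $b=\min(a,\lambda)$. Write $M=f_\nu^qM_1$, where $f_\nu$ does not divide $M_1$. We claim that
\begin{equation}\label{mult}
q\ge kb .
\end{equation}
The curve $\mathcal C$ contains no lines. It has finitely many singular points, flexes and multiple tangents, and only finitely many of its tangents pass through a given point. So we can choose a smooth point $z_0$ of $\mathcal C$ on $\mathcal C_\nu$, with $M_1(z_0)\ne0$, whose tangent $E_0$ meets $\mathcal C$ with multiplicity two at $z_0$ and with multiplicity one elsewhere. Then $M|_{E_0}$ vanishes at $z_0$ to order exactly $2q$.

Take affine coordinates $(t,t')$ in which $z_0=(0,0)$, $E_0=\{t'=0\}$, and $E_0\cap\mathcal C$ has no point at infinity. For small $\epsilon>0$ let $E_\epsilon\in\mathcal U$ be the line through the two points of $\mathcal C_\nu$ near $z_0$ with $t=\pm\ii\epsilon$. Then $E_\epsilon\to E_0$ and
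\[
L|_{E_\epsilon}=(t^2+\epsilon^2)^aR_\epsilon(t),\qquad R_\epsilon\to R_0,\qquad R_0(0)\ne0 .
\]
By Step 3, \eqref{prop} holds on $E_\epsilon$ for a splitting with $L_\pm(\pm\ii\epsilon)=0$. Along a sequence $\epsilon\to0$, the corresponding spaces $X_\epsilon$ converge to a space $X_0$ of dimension $2k$. Then $M|_{E_0}$ is a multiple of the Wronskian of $X_0$. We shall show that every $g\in X_0$ is divisible by $t^b$. The Wronskian is then divisible by $t^{2kb}$, and \eqref{mult} follows.

Suppose that $g\in X_0$ vanishes at $0$ to order $r<b$, and let $X_\epsilon\ni g_\epsilon\to g$. Let $N_\epsilon$ be the largest modulus of the coefficients of $s\mapsto g_\epsilon(\epsilon s)$. Then $\liminf\epsilon^{-r}N_\epsilon>0$. So along a subsequence $g_\epsilon(\epsilon s)/N_\epsilon\to G(s)$, where $G\ne0$ and $\deg G\le r$. Apply \eqref{res} to $g_\epsilon$ with $l\le r$. The residues at the zeros of $R_\epsilon$ remain bounded, since distinct zeros of $R_\epsilon$ stay apart from each other and from $0$. The residue at $\ii\epsilon$ equals
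\[
\frac{N_\epsilon\,\epsilon^{l+1-2a}}{R_0(0)}\Big(\operatorname*{Res}_{s=\ii}\frac{G(s)s^l}{(1+s^2)^a}+o(1)\Big).
\]
The factor in front tends to infinity, because $r+l\le2a-2$. Hence
\[
\int_\RR\frac{G(s)\,s^l}{(1+s^2)^a}\,ds=0,\qquad0\le l\le r .
\]
It follows that $\int_\RR|G|^2(1+s^2)^{-a}ds=0$, a contradiction. This proves \eqref{mult}.

\emph{Step 5: counting degrees.} Since $\deg M=2k\lambda$, \eqref{mult} gives
\[
\sum_\nu n_\nu\min(a_\nu,\lambda)\le2\lambda<2m=\sum_\nu n_\nu a_\nu .
\]
So $a_\nu>\lambda$ for some $\nu$. As $n_\nu\ge2$, the first inequality then shows that $n_\nu=2$ and that there is no other factor. Thus $L$ is the $m$-th power of a complex quadratic form. Since $L>0$ on $\RR^3\setminus\{0\}$, this form has constant argument there and may be taken positive definite.
\end{proof}

\section{Unbounded derivatives in dimensions $n\ge3$}\label{sC}

\subsection{The scheme of the proof}

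Let $L$ be as in Theorem~\ref{t2}. By Proposition~\ref{pA}, after a rotation we may assume that $\sigma(\xi'):=\sigma((\xi',0),e_n)$ is not linear on $\RR^{n-1}$. The rotation does not affect \eqref{MMW}. Put
\[
H=\{x_n=0\},\qquad P=x_n^\lambda/\lambda!,\qquad f=L(\phi_0P),
\]
where $\phi_0\in C_0^\infty(B_1)$ equals $1$ near $\overline{B_{1/2}}$. Then $f\in C_0^\infty(C_{1/2,1})$. For a compact set $\Sigma\subset\overline{B_{1/2}}$ let $W_\Sigma$ be the space of all $w\in\Wo(B_1)$ which are flat on $\Sigma$. Define $u_\Sigma\in W_\Sigma$ by
\[
\B(u_\Sigma,\varphi)=\int f\varphi\,dx,\qquad\varphi\in W_\Sigma .
\]
By Plancherel's theorem, $\B$ is an equivalent scalar product on $\Wo(B_1)$, and $u_\Sigma$ is the orthogonal projection of $\phi_0P$ onto $W_\Sigma$.

We start from $\Sigma=H\cap\overline{B_{1/2}}$, for which $u_\Sigma=\phi_0P$. We bend $\Sigma$ in a block of annuli so that $\partial_n^\lambda u_\Sigma(O)$ grows by a fixed factor, replace the outer part of the surface by a finite set, and repeat. In odd dimensions a block is one dyadic annulus. In even dimensions a block at scale $2^{-T}$ consists of $T$ annuli, each bent by an amount of order $1/T$.

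\subsection{Solutions near a hyperplane}

We call $w\in W^{m,2}(B_\rho)$ an \emph{$H$-solution} in $B_\rho$ if it is flat on $H\cap B_\rho$ and $\B(w,\varphi)=0$ for all $\varphi\in W^{m,2}$ which are flat on $H$ and compactly supported in $B_\rho$.

\begin{lemma}\label{lflat}
If $w$ is an $H$-solution in $B_\rho$, then $\Lambda(w):=\partial_n^\lambda w(O)$ exists, and
\[
|\Lambda(w)|\le C\|w\|_{(\rho)},\qquad\|w-\Lambda(w)P\|_{(r)}\le C(r/\rho)^{1/2}\|w\|_{(\rho)},\quad0<r\le\rho .
\]
\end{lemma}

\begin{proof}
Let $\rho=1$ and $\|w\|_{(1)}=1$. Testing with $\phi^{2m}w$, where $\phi$ is a cut-off function, gives the Caccioppoli inequality $\|w\|_{W^{m,2}(B_t)}\le C_{t,t'}\|w\|_{W^{m-1,2}(B_{t'})}$ for $t<t'\le1$. Difference quotients in $x'$ are again $H$-solutions. So each derivative $\partial_{x'}^\beta w$ is bounded in $W^{m,2}(B_{3/4})$.

By the Sobolev embedding in $x'$, the map $x'\mapsto w(x',\cdot)\in W^{m,2}(-\frac12,\frac12)$ is smooth for $|x'|\le\frac12$, with uniform bounds. Consequently $w$ is bounded in $C^{m-1,1/2}(B_{1/2})$, and $\int_{B_r}|\nabla^mw|^2\le Cr^{n-1}$. By flatness, the Taylor polynomial of $w$ of degree $\lambda$ at $O$ is $\Lambda(w)P$. Since $\lambda\le m-1$, the estimates follow.
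\end{proof}

\begin{lemma}\label{lv}
There are real functions $\psi\in C_0^\infty(\{1<|x'|<2\})$ and $v\in C^m(\RR^n)$ such that
\begin{enumerate}
\item[(i)] $|\nabla^lv(x)|\le C(1+|x|)^{-m}$ for $l\le m$;
\item[(ii)] on $H$ one has $\partial_n^lv=0$ for $l<\lambda-1$, and $\partial_n^{\lambda-1}v=\psi$;
\item[(iii)] $\B(v,\varphi)=0$ for all $\varphi\in W^{m,2}(\RR^n)$ which are flat on $H$;
\item[(iv)] $\partial_n^\lambda v(O)=-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The multiplier $\ii\sigma(\xi')$ is a convolution with a real distribution on $\RR^{n-1}$, homogeneous of degree $-n$ and smooth away from the origin. This distribution is not supported at the origin, for otherwise $\sigma$ would be a polynomial, hence linear. By homogeneity it does not coincide with a polynomial on $\{1<|x'|<2\}$. So there is a real $\psi$ supported in this annulus such that $\hat\psi$ vanishes at $0$ to any prescribed order and $(\ii\sigma(D')\psi)(0)=-1$, where $D'=-\ii\nabla_{x'}$.

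Let the Fourier transform of $v$ in $x'$ be $\hat\psi(\xi')K(\xi',x_n)$, where
\[
K(\xi',x_n)=\ii^{1-\lambda}\Big(\int_\RR\frac{\pi_{\lambda-1}(t)^2}{L(\xi',t)}\,dt\Big)^{-1}\int_\RR e^{\ii x_nt}\,\frac{\pi_{\lambda-1}(t)}{L(\xi',t)}\,dt .
\]
The last integral may be differentiated $m$ times in $x_n$. A shift of the contour and homogeneity give
\[
|\partial_{\xi'}^\beta\partial_n^lK|\le C_\beta\,|\xi'|^{1-\lambda+l-|\beta|}e^{-c|\xi'||x_n|},\qquad l\le m .
\]
If $\hat\psi$ vanishes to a sufficiently high order, (i) follows by integration by parts in $\xi'$. In particular $v\in W^{m,2}(\RR^n)$, since $2m>n$.

By orthogonality, $\partial_n^lK(\xi',0)$ equals $0$ for $l<\lambda-1$ and $1$ for $l=\lambda-1$. Since $t^\lambda=\pi_\lambda+\sigma t^{\lambda-1}+\cdots$, it equals $\ii\sigma(\xi')$ for $l=\lambda$. This gives (ii) and (iv). For the full Fourier transform, $L(\xi)\hat v(\xi)$ is a polynomial in $\xi_n$ of degree less than $\lambda$. On the other hand, $\int\xi_n^l\hat\varphi\,d\xi_n=0$ for $l<\lambda$ if $\varphi$ is flat on $H$. This gives (iii). Finally, we replace $v$ by its real part.
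\end{proof}

\subsection{Main estimates. Bending a block of annuli}

Fix $h_0\in C_0^\infty(C_{1,2})$ with $h_0(x',0)=\psi(x')$. Given $\rho=2^{-I}$, with $I\ge1$ an integer, and an integer $N\ge2$, put
\[
\begin{array}{llll}
T=I+N,&\tau=1,&\mu=2^{-T/2}&\quad\text{if $n$ is odd},\\[2pt]
T=2I+N,&\tau=T,&\mu=T^{1/2}&\quad\text{if $n$ is even}.
\end{array}
\]
Further, let
\[
\rho'=2^{-T-\tau},\qquad h(x)=\sum_{j=T+1}^{T+\tau}2^{-j}h_0(2^jx),\qquad\Psi_s(x)=x+s\,h(x)e_n .
\]
The function $h$ is supported in $G=C_{\rho',2^{-T}}$, and $|\nabla^lh|\le C_l|x|^{1-l}$. So for real $|s|\le c$ the map $\Psi_s$ is a diffeomorphism, equal to the identity outside $G$.

\begin{proposition}\label{pamp}
For every sufficiently small $\kappa>0$ there is $N$ with the following property. Let $\Sigma\subset\overline{B_{1/2}}$ be compact, $\Sigma\cap B_\rho=H\cap B_\rho$, and suppose that $u=u_\Sigma$ satisfies
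\begin{equation}\label{inv}
\|u-\Lambda(u)P\|_{(\rho)}<\Lambda(u).
\end{equation}
Let $\Sigma'=\Psi_{\kappa/\tau}(\Sigma)$ and $u'=u_{\Sigma'}$. Then
\begin{equation}\label{amp1}
(1+\kappa/2)\Lambda(u)<\Lambda(u')<(1+2\kappa)\Lambda(u),
\end{equation}
\begin{equation}\label{amp2}
\|u'-\Lambda(u)P\|_{(\rho')}+\frac\tau\mu\,|u'-u|_*<C\kappa\,\Lambda(u),
\end{equation}
where $C$ does not depend on $\kappa$, $N$, $\rho$ or $\Sigma$.
\end{proposition}

\begin{proof}
By linearity we may assume that $\Lambda(u)=1$. Put $\epsilon=(2^{-T}/\rho)^{1/2}$. Then $\epsilon\tau=2^{-N/2}$ for odd $n$, and $\epsilon\tau\le T2^{-T/4}$ for even $n$. We choose $N$ so that $\epsilon\tau\le\kappa$ for all $I$.

Let $[w]=\sum_{l\le m}\||x|^{l-m}\nabla^lw\|_{L^2(G)}$. By Lemma~\ref{lH},
\begin{equation}\label{b1}
[w]\le C\tau|w|_*,\qquad\|w\|_{(\rho')}\le C\frac\tau\mu|w|_*,\qquad w\in W_\Sigma .
\end{equation}
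Write $u=P+R$. By \eqref{inv} and Lemma~\ref{lflat}, $\|R\|_{(r)}\le C\epsilon$ for $r\le2^{-T}$. The number $2\lambda+n-2m$ equals $1$ for odd $n$ and $0$ for even $n$. So summation over the dyadic annuli in $G$ gives
\begin{equation}\label{b2}
[P]\le C\mu,\qquad\|\nabla^mu\|_{L^2(G)}\le[R]\le C\epsilon\mu .
\end{equation}

\emph{Step 1: analytic dependence on $s$.} Let $\B_s(w,\varphi)=\B(w\circ\Psi_s^{-1},\varphi\circ\Psi_s^{-1})$. After the change of variables, $\partial_i$ becomes $\partial_i-s\,\partial_ih\,(1+s\partial_nh)^{-1}\partial_n$, and the Jacobian is $1+s\partial_nh$. So the bilinear form $\B_s$ extends holomorphically to complex $|s|\le c$, and
\begin{equation}\label{b3}
|(\B_s-\B)(w,\varphi)|\le C|s|\big([w]\,|\varphi|_*+\|\nabla^mw\|_{L^2(G)}[\varphi]+|s|\,[w][\varphi]\big).
\end{equation}
By \eqref{b1}, for $|s|\le c/\tau$ the form $\B_s$ is a small perturbation of $\B$ on the complexification of $W_\Sigma$. Hence the solution $u_s$ of $\B_s(u_s,\varphi)=\int f\varphi$ in this space is holomorphic in $s$. For real $s$ we have $u_s\circ\Psi_s^{-1}=u_{\Psi_s(\Sigma)}$.

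Since $\B_s(u_s-u,\varphi)=-(\B_s-\B)(u,\varphi)$, the estimates \eqref{b1}--\eqref{b3} and the inequality $\epsilon\tau\le1$ give
\begin{equation}\label{b4}
|u_s-u|_*\le C|s|\mu,\qquad\|u_s-u\|_{(\rho')}\le C|s|\tau .
\end{equation}
Each $u_s$ is an $H$-solution in $B_{\rho'}$. By Lemma~\ref{lflat}, $\Lambda(u_s)$ is holomorphic and bounded by $C$ for $|s|\le c/\tau$. Denote by a dot the derivative at $s=0$. Cauchy's estimate yields
\begin{equation}\label{b5}
|\Lambda(u_s)-1-s\Lambda(\dot u)|\le C|s\tau|^2,\qquad|s|\le c/(2\tau).
\end{equation}

\emph{Step 2: the first variation.} This is a computation of Hadamard's type. Since $\nabla^mP=0$, we have $\dot\B(P,\varphi)=-\B(h\partial_nP,\varphi)$. By \eqref{b1}--\eqref{b3}, $|\dot\B(R,\varphi)|\le C\epsilon\mu\tau|\varphi|_*$. Therefore
\begin{equation}\label{b6}
\B(\dot u,\varphi)=-\dot\B(u,\varphi)=\B(h\partial_nP,\varphi)+O(\epsilon\mu\tau|\varphi|_*),\qquad\varphi\in W_\Sigma .
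\end{equation}
With $v$ from Lemma~\ref{lv}, put
\[
V(x)=\chi(2x/\rho)\sum_{j=T+1}^{T+\tau}2^{-j\lambda}v(2^jx),\qquad z=h\,\partial_nP-V .
\]
The function $z$ is supported in $B_\rho$ and is flat on $H$ by (ii). So $z\in W_\Sigma$. In $B_{\rho'}$ we have $z=-V$. Hence $z$ is an $H$-solution there by (iii), and $\Lambda(z)=\tau$ by (iv).

Let $\varphi\in W_\Sigma$ and $\phi=\chi(4\,\cdot/\rho)$. By (iii), $\B(V,\phi\varphi)=0$. The integrand of $\B(V,(1-\phi)\varphi)$ is supported in $C_{\rho/4,\rho}$. On this annulus, the $L^2$ norm of $\nabla^m((1-\phi)\varphi)$ is at most $C\tau|\varphi|_*$ by \eqref{H1}. By (i),
\[
\|\nabla^mV\|_{L^2(C_{\rho/4,\rho})}\le C\rho^{\lambda-m+n/2}\sum_{j>T}(2^j\rho)^{-\lambda}\le C\rho^{\lambda-m+n/2}\epsilon^2\le C\epsilon\mu .
\]
Thus $|\B(V,\varphi)|\le C\epsilon\mu\tau|\varphi|_*$. Comparing with \eqref{b6}, we get $|\dot u-z|_*\le C\epsilon\mu\tau$. By \eqref{b1} and Lemma~\ref{lflat},
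\begin{equation}\label{b7}
|\Lambda(\dot u)-\tau|\le C\epsilon\tau^2\le C\kappa\tau .
\end{equation}

\emph{Step 3.} Take $s=\kappa/\tau$. In $B_{\rho'}$ we have $u'=u_s$. So \eqref{b5} and \eqref{b7} give $|\Lambda(u')-1-\kappa|\le C\kappa^2$, which implies \eqref{amp1} for small $\kappa$. By \eqref{b4}, $\|u'-P\|_{(\rho')}\le C\kappa+C\epsilon\le C\kappa$. Finally,
\[
u'-u=(u_s-u)\circ\Psi_s^{-1}+(P\circ\Psi_s^{-1}-P)+(R\circ\Psi_s^{-1}-R).
\]
The first term has norm $|\cdot|_*$ at most $Cs\mu$, by \eqref{b4} and the boundedness of $\B_s$ on $W_\Sigma$. The other two are supported in $G$ and have norms at most $Cs\mu$ and $C\epsilon\mu$. Since $\epsilon\le s$, this proves \eqref{amp2}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
\emph{The domain.} Fix a small $\kappa$ and the corresponding $N$. We construct numbers $\rho_i$ and increasing finite sets $F_i\subset\overline{B_{1/2}}\setminus B_{\rho_i}$ such that $u_i=u_{\Sigma_i}$, where $\Sigma_i=F_i\cup(H\cap\overline{B_{\rho_i}})$, satisfies \eqref{inv} with $\rho=\rho_i$. We start with $\rho_0=1/2$ and $F_0=\emptyset$, so that $u_0=\phi_0P$.

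Given $\Sigma_i$, apply Proposition~\ref{pamp}. Denote its parameters by $T_i,\tau_i,\mu_i$, and put $\rho_{i+1}=\rho'$. Let $F$ run through an increasing sequence of finite subsets of $\Sigma'\setminus B_{\rho'}$ which contain $F_i$ and have dense union. The spaces $W_{F\cup(H\cap\overline{B_{\rho'}})}$ decrease to $W_{\Sigma'}$, because $W^{m,2}\subset C^{\lambda-1}$. So the corresponding orthogonal projections of $\phi_0P$ converge to $u'$ in $\Wo(B_1)$. By Lemma~\ref{lflat}, the values of $\Lambda$ converge as well.

We take $F_{i+1}=F$ so far along the sequence that the strict inequalities \eqref{amp1} and \eqref{amp2} hold with $u_i,u_{i+1}$ in place of $u,u'$. For small $\kappa$ they imply \eqref{inv} for $u_{i+1}$ and $\rho_{i+1}$. One more density requirement on $F$ will be imposed below. Put
\[
K=\{O\}\cup\bigcup_iF_i,\qquad\Omega=B_1\setminus K .
\]
Since $F_{i+1}\setminus F_i\subset\overline{B_{\rho_i}}$, the only accumulation point of $K$ is $O$.

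\emph{The solution.} Let $\Lambda_i=\Lambda(u_i)$. We have $T_{i+1}=T_i+1+N$ for odd $n$, and $T_{i+1}=4T_i+N$ for even $n$. In both cases $\mu_{i+1}/\tau_{i+1}\le\frac12\mu_i/\tau_i$. By \eqref{amp1}, the numbers $\Lambda_i\mu_i/\tau_i$ decrease geometrically. By \eqref{amp2}, $u_i$ converges in $\Wo(B_1)$ to some $u$, and $|u-u_{i+1}|_*\le C\kappa\Lambda_i\mu_i/\tau_i$.

The limit is flat on $K$, so $u\in\Wo(\Omega)$ by Lemma~\ref{lH}. Each $\varphi\in C_0^\infty(\Omega)$ belongs to $W_{\Sigma_i}$ for large $i$. Hence $u$ solves \eqref{D}. By \eqref{H2} and \eqref{amp2},
\[
\|u-\Lambda_iP\|_{(\rho_{i+1})}\le C\kappa\Lambda_i .
\]
For small $\kappa$ it follows that
\[
\sup_{B_{\rho_{i+1}}}|u|\ge c\,\Lambda_i\,\rho_{i+1}^\lambda\ge c\,(1+\kappa/2)^i\rho_{i+1}^\lambda .
\]
Here $\log(1/\rho_{i+1})=O(i)$ for odd $n$, and $\log(1/\rho_{i+1})=O(4^i)$ for even $n$. This proves \eqref{growth}. Since $u$ is flat at $O$, Taylor's formula shows that $\nabla^\lambda u$ is unbounded.

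\emph{The capacities.} For $q\in\Pi$ and $Y\subset C_{1,2}$ put $J(q,Y)=\sup_Y\sum_{l<\lambda}|\nabla^lq|$. Let $s=\kappa/\tau_i$ and $T_i<j\le T_i+\tau_i$. At the $i$-th step, $2^j\Sigma'\cap C_{1,2}$ is the graph
\[
Y_s=\{(x',s\psi(x')):\ 1<|x'|<2\}.
\]
It contains a fixed nonempty relatively open subset $H_0$ of $H$.

Suppose that $q=q_1+|x|q_2\in\Pi$ is flat on $H_0$, where $q_1\in\PP_\lambda$ and $q_2\in\PP_{\lambda-1}$. By analyticity, $q$ is flat on the connected set $H\setminus\{O\}$. By parity, so are $q_1$ and $q_2$ separately. Hence both are divisible by $x_n^\lambda$, and $q\in\RR P$. Thus the seminorm $J(\cdot,H_0)$ on $\Pi$ has kernel $\RR P$.

Let $\|q\|_{L^2(S^{n-1})}=1$ and $\delta=J(q,Y_s)$. Then $q=tP+O(\delta)$ for some $t\in\RR$, and $1\le C(|t|+\delta)$. Since $\partial_n^{\lambda-1}P=s\psi$ on $Y_s$, we also have $|t|s\le C\delta$. Therefore $\delta\ge cs$. By compactness, the same bound with $c/2$ holds for all such $q$ and all sufficiently dense finite subsets of $Y_s$. We require $F_{i+1}$ to be this dense in each of the $\tau_i$ annuli.

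Applying the Sobolev embedding to $U$ in \eqref{gamma}, we obtain $\gamma_j\ge c\kappa^2/\tau_i^2$ for $T_i<j\le T_i+\tau_i$. So every block contributes at least $c\kappa^2$ to the series in \eqref{MMW}, for either parity of $n$. The series diverges, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S.\,Agmon, {\it Maximum theorems for solutions of higher order elliptic equations}, Bull. Amer. Math. Soc. 66 (1960), 77--80.

\bibitem{ACGH} E.\,Arbarello, M.\,Cornalba, P.\,Griffiths, J.\,Harris, {\it Geometry of algebraic curves, Vol. I}, Springer, New York, 1985.

\bibitem{BM} A.\,Barton, S.\,Mayboroda, {\it Higher-order elliptic equations in non-smooth domains: history and recent results}, arXiv:1508.04993.

\bibitem{F} P.\,Funk, {\it \"Uber eine geometrische Anwendung der Abelschen Integralgleichung}, Math. Ann. 77 (1915), 129--135.

\bibitem{J} F.\,John, {\it Plane waves and spherical means applied to partial differential equations}, Interscience, New York, 1955.

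\bibitem{Ko} V.\,Kozlov, {\it Singularities of solutions of the Dirichlet problem for elliptic equations in a neighborhood of corner points}, Leningrad Math. J. 1 (1990), no. 4, 967--982.

\bibitem{KMR} V.\,Kozlov, V.\,Maz'ya, J.\,Rossmann, {\it Spectral problems associated with corner singularities of solutions to elliptic equations}, Amer. Math. Soc., Providence, RI, 2001.

\bibitem{Li} H.\,Li, {\it Counterexamples for polyharmonic Dirichlet problems and $m$-harmonic capacity}, arXiv:2611.39554.

\bibitem{LSW} W.\,Littman, G.\,Stampacchia, H.F.\,Weinberger, {\it Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa (3) 17 (1963), 43--77.

\bibitem{MM1} S.\,Mayboroda, V.\,Maz'ya, {\it Boundedness of the gradient of a solution and Wiener test of order one for the biharmonic equation}, Invent. Math. 175 (2009), 287--334.

\bibitem{MM2} S.\,Mayboroda, V.\,Maz'ya, {\it Regularity of solutions to the polyharmonic equation in general domains}, Invent. Math. 196 (2014), 1--68.

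\bibitem{MM3} S.\,Mayboroda, V.\,Maz'ya, {\it Polyharmonic capacity and Wiener test of higher order}, Invent. Math. 211 (2018), 779--853; arXiv:1411.4202.

\bibitem{M} V.\,Maz'ya, {\it The Wiener test for higher order elliptic equations}, Duke Math. J. 115 (2002), 479--512.

\bibitem{MN} V.\,Maz'ya, S.\,Nazarov, {\it The vertex of a cone can be irregular in the Wiener sense for a fourth-order elliptic equation}, Mat. Zametki 39 (1986), 24--28.

\bibitem{PV} J.\,Pipher, G.\,Verchota, {\it Maximum principles for the polyharmonic equation on Lipschitz domains}, Potential Anal. 4 (1995), 615--636.

\bibitem{V} G.\,Verchota, {\it Potentials for the Dirichlet problem in Lipschitz domains}, Potential theory -- ICPT 94, de Gruyter, Berlin, 1996, 167--187.

\bibitem{Wi} K.-O.\,Widman, {\it H\"older continuity of solutions of elliptic systems}, Manuscripta Math. 5 (1971), 299--308.

\bibitem{W} N.\,Wiener, {\it The Dirichlet problem}, J. Math. Phys. 3 (1924), 127--146.

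\end{thebibliography}
\end{document}
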